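\documentclass[12pt,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\ccr}{\mathrm{cr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\cha}{\mathrm{char}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[Resonance in different characteristics]{Resonance in different characteristics and a twist theorem for geodesic flows on spheres}
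\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The resonance theorem of Hingston and Rademacher attaches to a Finsler metric on $S^n$ and a coefficient field a number, the global mean frequency. We show that this number depends on the characteristic of the field, already for Riemannian metrics in every dimension $n\ge5$, and that two of its values can differ by a factor larger than $n/6$. We then prove that any such disagreement acts as a twist condition, for an arbitrary Reeb flow on the unit cotangent bundle. The pairs (length, average index) of the closed orbits come within bounded distance of every point of the sector between the two resonance lines. Hence the mean frequencies are dense in an interval, and the number of simple closed orbits has at least quadratic upper growth. As a consequence, for every $R$ there is a Riemannian sphere such that this growth persists for all Finsler metrics within a factor $R$ of it, with no assumption of reversibility or nondegeneracy.
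\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
{\footnotesize\tableofcontents}

\section{Introduction}

This article is about the role of the coefficient field in two results of Hingston and Rademacher~\cite{HR}. Let $\Lambda$ be the free loop space of $S^n$, $n\ge3$, and fix a Finsler metric. The critical level $\Cr(X)$ of a homology class $X$ is the least length at which it appears. The {\em resonance theorem} provides, for each field $\K$, a {\em global mean frequency} $\alpha_\K>0$ such that
$$
\deg(X)-\alpha_\K\,\Cr(X)
$$
is bounded on the nonzero homogeneous classes in $H_*(\Lambda;\K)$. A closed geodesic $\gamma$ has a length $\ell(\gamma)$, an average index $\hat i(\gamma)$, and a {\em mean frequency} $\alpha(\gamma)=\hat i(\gamma)/\ell(\gamma)$. The {\em density theorem} is a positive lower bound for $\sum 1/\hat i(\gamma)$, summed over the simple closed geodesics with $\alpha(\gamma)$ near $\alpha_\K$. Cieliebak, Oancea and Shelukhin~\cite{COS} recently carried both results over to Reeb flows, and to projective spaces in one particular characteristic.

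In these theorems the frequency belongs to a metric together with a field. To our knowledge it has remained open whether the field matters. It does not for Zoll or Katok metrics, since all their closed geodesics have the same mean frequency. Hingston and Rademacher remark in~\cite[\S3]{HR} that they know of no loop space in which even one critical level depends on the coefficients. The lowest class on $S^2$ was studied from this point of view by Chambers and Liokumovich~\cite{CL}. The closest earlier work is that of Kawamoto and Shelukhin~\cite{KS}. They discovered dependence on the coefficients for Hamiltonian spectral invariants of $\mathbb{C}P^n$, and applied it to dynamics and Hofer geometry.

We show that the field does matter, and that the discrepancy between two fields produces many more closed orbits than the density theorem does for either of them.

In~\S\ref{sec:freq} we recall the resonance theorem and express $\alpha_\K$ through based loops.

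In~\S\ref{sec:dep} we construct metrics with different frequencies:

\smallskip
{\bf Theorem A} {\sl (cf.~Theorems~\ref{thm:cup} and~\ref{thm:link}).
Let $m\ge2$ be an integer and $\eps>0$. Let $\K$ range over the fields whose characteristic divides $m$, and $\K'$ over all other fields, including $\Q$.

(a) For $n\ge6$ there is a Riemannian metric on $S^n$ with
$$
\alpha_{\K'}\ge\bigl(\lfloor n/6\rfloor+1-\eps\bigr)\,\alpha_{\K}.
$$

(b) For $n\ge5$ there is a Riemannian metric on $S^n$ with
$$
\alpha_{\K}\ge(2-\eps)\,\alpha_{\K'}.
$$}

In particular, resonance fails over $\Z$. A class can have a multiple whose critical level is lower by an amount proportional to its degree (Corollary~\ref{cor:Z}).

In~\S\ref{sec:windows} we use Rabinowitz loop homology to show that, away from the resonance line, filtered homology classes are short-lived.

In~\S\ref{sec:twist} we deduce our main dynamical result. It holds for the Reeb flow on the boundary of any fiberwise starshaped domain $V\subset T^*S^n$, $n\ge3$. For an interval $I$, let $\cS(I,T)$ be the set of simple closed orbits with $\alpha(\gamma)\in I$ and $\ell(\gamma)\le T$.

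\smallskip
{\bf Theorem B} {\sl (cf.~Theorems~\ref{thm:twist} and~\ref{thm:density}).
Suppose that $\alpha_{\K'}<\alpha_{\K}$ for two fields. Then there is a constant $C$ such that every point $(t,q)$ with $\alpha_{\K'}t\le q\le\alpha_{\K}t$ lies within distance $C$ of $(\ell(\gamma),\hat i(\gamma))$ for some closed orbit $\gamma$. Moreover, there is $c>0$ such that, for every interval $I\subset[\alpha_{\K'},\alpha_{\K}]$ of length $|I|>0$ and all large $T$,
$$
\sum_{\gamma\in\cS(I,T)}\frac1{\hat i(\gamma)}\ \ge\ c\,|I|\,T .
$$
In particular, $\limsup_{T\to\infty}\#\cS(I,T)/T^2>0$.}
\smallskip

One may read this as a Poincar\'e--Birkhoff theorem in which two characteristics take the place of the two boundary circles. It implies that $\alpha_\K$ is independent of $\K$ for every flow with finitely many simple closed orbits. The hypothesis is stable under large $C^0$-perturbations, which gives:

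\smallskip
{\bf Theorem C} {\sl (cf.~Corollary~\ref{cor:stable}).
Let $n\ge5$ and $1\le R<\max\{2,\lfloor n/6\rfloor+1\}$. There is a Riemannian metric $g$ on $S^n$ such that the conclusions of Theorem B hold for every Finsler metric $F$ with $|\cdot|_g\le F\le R\,|\cdot|_g$. More generally, they hold for every fiberwise starshaped domain $V$ with $D^*_gS^n\subset V\subset R\,D^*_gS^n$.}
\smallskip

Every Riemannian metric on a sphere~\cite{OAI}, or on any compact rank one symmetric space~\cite{CDZ}, is now known to have infinitely many closed geodesics. Quadratic growth is known for reversible Finsler metrics on $S^2$~\cite{Albach}. Without reversibility there is no such general statement, because of Katok's examples~\cite{Ziller}. The growth in Theorem C needs no reversibility, convexity or nondegeneracy, although $S^n$ is simply connected and the Betti numbers of $\Lambda$ are bounded. The principle that a whole interval of asymptotic slopes forces infinitely many closed orbits goes back to Ekeland--Hofer~\cite{EH} and Rademacher~\cite{Rad}. Their interval is defined by equivariant homology over one field, and no metric for which it has positive length was known to the authors of~\cite{HR}.

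We do not decide whether $\alpha_\K$ can depend on $\K$ for $n=3,4$. We also do not prove that the lower limit of $\#\cS(I,T)/T^2$ is positive.

\section{The global mean frequency}\label{sec:freq}

Throughout, $n\ge3$, loops are of class $H^1$, and homology classes are homogeneous. Let $V\subset T^*S^n$ be a compact fiberwise starshaped domain with smooth boundary. We write $SH_*^{<t}$, $SH_*^{(a,b)}$ and $SH_*^{>t}$ for its filtered symplectic homology, and $\ell(\gamma)$ for the action of a closed Reeb orbit on $\p V$. Since $S^n$ is spin, Viterbo's theorem gives $SH_*\cong H_*\Lambda$ with any coefficients~\cite{Abouzaid}. If $V$ is the unit codisc bundle of a Finsler metric, then $SH_*^{<t}$ is the homology of the space of loops of length less than $t$.

For $X\neq0$ in $H_*(\Lambda;\K)$, let $\Cr(X)$ be the infimum of the $t$ for which $X$ comes from $SH_*^{<t}$. For $\xi\ne0$ in $H^*(\Lambda;\K)$, let $\ccr(\xi)$ be the supremum of the $t$ for which $\xi$ vanishes on the image of $SH_*^{<t}$.

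\begin{theorem}[{\cite[Theorem~1.1]{HR} for Finsler metrics, \cite[\S8]{COS} for starshaped domains}]\label{thm:res}
For every $V$ and every field $\K$ there are constants $\lambda_\K,C>0$ such that, for all $X$ and $\xi$ as above,
$$
|\Cr(X)-\lambda_\K\deg(X)|\le C,\qquad |\ccr(\xi)-\lambda_\K\deg(\xi)|\le C.
$$
\end{theorem}

The global mean frequency is $\alpha_\K=1/\lambda_\K$. Critical levels increase with the domain and scale linearly, so
\begin{equation}\label{eq:mono}
V\subset V'\subset RV\quad\Longrightarrow\quad \lambda_\K(V)\le\lambda_\K(V')\le R\,\lambda_\K(V).
\end{equation}

{\bf Based loops. }
Fix a Riemannian metric and a point $*\in S^n$, and let $\Omega$ be the space of loops based at $*$. Its Pontryagin ring is $H_*(\Omega;\K)=\K[x]$ with $\deg x=n-1$. We define critical levels in $\Omega$ by length as well.

Write $S^n=\R^n\cup\{*\}$. The class $x$ is represented by the family of {\em vertical lines} $\{\theta\}\times\R$, $\theta\in\R^{n-1}$, closed up at $*$, together with the constant loop for $\theta=\infty$. We parametrize them proportionally to round arc length. The adjoint map $S^{n-1}\times S^1\to S^n$ has degree $\pm1$.

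\begin{lemma}\label{lem:based}
For every choice of $*$ we have
$$
(n-1)\lambda_\K=\lim_{k\to\infty}\frac{\Cr(x^k)}k\le\Cr(x).
$$
\end{lemma}

\begin{proof}
The sequence $\Cr(x^k)$ is subadditive, so the limit exists and is at most $\Cr(x)$. Consider the Wang sequence of the evaluation map $\Lambda\to S^n$,
$$
H_{j+n}\Lambda\xrightarrow{\ i_!\ }H_j\Omega\xrightarrow{\ d\ }H_{j+n-1}\Omega\xrightarrow{\ i_*\ }H_{j+n-1}\Lambda .
$$
We have $d(x^k)=0$ for even $k$, see~\cite{CJY}. Thus $x^k=i_!X_k$ for some $X_k$ if $k$ is even, and $i_*x^k\neq0$ if $k$ is odd.

Clearly $\Cr(i_*x^k)\le\Cr(x^k)$. The class $i_!X_k$ is obtained by capping with the Thom class of a small ball around $*$ and joining the starting points of the loops to $*$ by short segments. Hence $\Cr(i_!X_k)\le\Cr(X_k)+1$. Now apply Theorem~\ref{thm:res} to the classes $i_*x^k$ and $X_k$.
\end{proof}

\section{Dependence on the characteristic}\label{sec:dep}

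We will find subsets of $S^n$ that every cycle representing $x^k$ has to visit many times in one characteristic, but not in another. We then place these subsets far from each other.

{\bf Words. }
The following classes are a version of Chen's iterated integrals~\cite{Chen} with supports. A {\em letter} of degree $d\ge1$ is a class $u\in H^{d+1}(S^n,S^n\setminus Z;\K)$, where $Z\subset S^n\setminus\{*\}$ is a given compact set, called its support. A {\em word} $w=u_1\cdots u_r$ is a sequence of letters such that consecutive supports $Z_j$, $Z_{j+1}$ are disjoint. Its degree is the sum of the degrees of its letters.

Let $\Delta_r=\{0\le s_1\le\dots\le s_r\le1\}$ and consider
$$
\ev:\Omega\times\Delta_r\to(S^n)^r,\qquad(\gamma,s)\mapsto(\gamma(s_1),\dots,\gamma(s_r)).
$$
The image of $\Omega\times\p\Delta_r$ misses $Z_1\times\dots\times Z_r$. We can therefore integrate over $\Delta_r$ and define
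$$
\kappa_w=\ev^*(u_1\times\dots\times u_r)/[\Delta_r]\in H^{\deg w}(\Omega;\K),\qquad\kappa_\emptyset=1.
$$
By naturality, $\kappa_w$ does not change if the supports are enlarged, as long as consecutive ones stay disjoint and avoid $*$. The same formula defines $\kappa_w$ on the space of paths from $*$ to $S^n\setminus Z_r$.

\begin{proposition}\label{prop:word}
Let $w=u_1\cdots u_r$, $r\ge2$, be a word of degree $n-1$ with pairwise disjoint supports and with $\la\kappa_w,x\ra\neq0$. If the supports have mutual distance at least $1$ for a Riemannian metric, then $(n-1)\lambda_\K\ge r$.
\end{proposition}

\begin{proof}
Let $c:\Omega\times\Omega\to\Omega$ be concatenation, and let $z$ be any word with $l$ letters. Cut $\Delta_l$ into the pieces $\{s_j\le\frac12\le s_{j+1}\}\cong\Delta_j\times\Delta_{l-j}$. A concatenated loop is at $*$ at time $\frac12$, so the boundaries of these pieces are mapped outside the product of the supports. This gives
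$$
c^*\kappa_z=\sum_{z=z'z''}\pm\,\kappa_{z'}\times\kappa_{z''}.
$$
Apply this repeatedly to $z=w^k$. Then $\la\kappa_{w^k},x^k\ra$ is a sum over the decompositions $w^k=z_1\cdots z_k$ of the terms $\pm\prod_i\la\kappa_{z_i},x\ra$. A term vanishes unless each $z_i$ has degree $n-1$. Since letters have positive degree, this forces $z_i=w$ for all $i$. Hence
$$
\la\kappa_{w^k},x^k\ra=\pm\la\kappa_w,x\ra^k\neq0 .
$$
A loop of length less than $rk-1$ cannot visit the $rk$ supports of $w^k$ in order. So $\kappa_{w^k}$ restricts to zero on the space of such loops, and $\Cr(x^k)\ge rk-1$. The claim follows from Lemma~\ref{lem:based}.
\end{proof}

{\bf Stretching. }
Let $g_0$ be the round metric, and let $h_1,\dots,h_r:S^n\to[0,\frac12]$ be smooth functions with disjoint supports. For $\eps>0$ set
$$
g_\eps=\eps^2g_0+dh_1^2+\dots+dh_r^2 .
$$
For a path $\gamma$, let $v(\gamma)$ be the sum of the total variations of the functions $h_j\circ\gamma$.

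\begin{lemma}\label{lem:stretch}
(i) The sets $\{h_j=\frac12\}$ have mutual $g_\eps$-distance at least $1$.

(ii) Suppose that a nonzero multiple of $x\in H_{n-1}(\Omega;\K)$ is represented by a cycle of loops with $v\le1$ and $g_0$-length at most $L$. Then $(n-1)\lambda_\K(g_\eps)\le1+\eps L$.
\end{lemma}

\begin{proof}
Since the supports are disjoint, the $g_\eps$-length of $\gamma$ lies between $v(\gamma)$ and $v(\gamma)+\eps\,\ell_{g_0}(\gamma)$. The lower bound gives (i). The upper bound and Lemma~\ref{lem:based} give (ii).
\end{proof}

{\bf Torsion cup products. }
Fix $m\ge2$. We call a connected space {\em $m$-acyclic} if its reduced homology with coefficients in $\Z[1/m]$ vanishes. The next lemma says that such regions behave like balls once $m$ is inverted.

\begin{lemma}\label{lem:acyclic}
Let $B_1,\dots,B_r\subset S^n$ be disjoint compact $m$-acyclic submanifolds of codimension $0$. Assume that each $B_j$ and each $\p B_j$ is simply connected. Choose disjoint outer collars of the $B_j$. Let $h_j$ equal $\frac12$ near $B_j$, decrease as a function of the collar coordinate, and vanish near the outer end of the collar and beyond.

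Then, for a suitable base point and some power $N$ of $m$, the class $Nx\in H_{n-1}(\Omega;\Z)$ is represented by loops with $v\le1$.
\end{lemma}

\begin{proof}
Let $W$ be the closure of the complement of the $B_j$ and their collars. It is simply connected by van Kampen's theorem. By Alexander duality and the Mayer--Vietoris sequence, the reduced $\Z[1/m]$-homology of $W$ and of each $\p B_j$ vanishes in degrees below $n-1$.

We apply Serre's version of the Hurewicz theorem~\cite{Serre}. After inverting $m$, the Hurewicz maps of $W$ and $\p B_j$ in degree $n-1$ are isomorphisms, and $\pi_{n-1}(B_j)$ vanishes. So there are maps $f_j:S^{n-1}\to\p B_j$, all of the same degree $N$, a power of $m$. We regard them also as maps to the outer ends of the collars. The Hurewicz image of $\sum_j[f_j]\in\pi_{n-1}(W)$ is $\pm N[\p W]=0$. After multiplying all $f_j$ by a further power of $m$, we may therefore assume that $\sum_j[f_j]=0$ in $\pi_{n-1}(W)$ and that $[f_j]=0$ in $\pi_{n-1}(B_j)$.

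Choose $r$ round balls in $\R^n$, each surrounded by a spherical shell, such that no vertical line meets two of the shells. Define $F:S^n\to S^n$ as follows. On the $j$-th shell it is $f_j\times\mathrm{id}$, with values in the $j$-th collar. On the $j$-th ball it is a null-homotopy of $f_j$ in $B_j$. On the rest of the sphere it is an extension with values in $W$, which exists because $\sum_j[f_j]=0$. We may smooth $F$ without changing the functions $h_j\circ F$.

The map $F$ has degree $N$, as one sees over a point of a collar. So it sends the family of vertical lines to a representative of $Nx$. The function $h_j\circ F$ is a nonincreasing function of the distance to the $j$-th centre. Along a vertical line at most one of these functions is nonzero, and its variation is at most $1$.
\end{proof}

\begin{theorem}\label{thm:cup}
Let $r\ge2$, $n\ge6(r-1)$ and $m\ge2$. There are a constant $L$ and Riemannian metrics $g_\eps$ on $S^n$, $\eps>0$, such that
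\begin{align*}
(n-1)\lambda_\K(g_\eps)&\ge r &&\text{if $\cha\K$ divides $m$,}\\
(n-1)\lambda_\K(g_\eps)&\le1+\eps L &&\text{otherwise.}
\end{align*}
\end{theorem}

\begin{proof}
{\it The construction.} The $2$-complex $S^1\cup_me^2$ embeds in $\R^5$, so its suspension $S^2\cup_me^3$ embeds in $\R^6$. Hence $Y=(S^2\cup_me^3)^{r-1}$ embeds as a polyhedron in $S^n$, with codimension at least $3$. It is simply connected and $m$-acyclic.

Let $B$ be a smooth regular neighbourhood of $Y$, and let $P=\p B$. By general position $P$ is simply connected. By Alexander duality and the Mayer--Vietoris sequence, it has the $\Z[1/m]$-homology of $S^{n-1}$. Choose an outer collar $P\times[0,r+1]$ of $B$, attached along $P\times\{r+1\}$. Let $P_0$ be $P$ minus an open ball, and let
$$
B_j=P_0\times[j-\tfrac14,\,j+\tfrac14],\qquad j=1,\dots,r,
$$
with rounded corners. Then $B_j$ is simply connected and $m$-acyclic. Its boundary is the double of $P_0$, and is simply connected. Take $h_j$ as in Lemma~\ref{lem:acyclic}, and the associated metrics $g_\eps$. Lemmas~\ref{lem:acyclic} and~\ref{lem:stretch}(ii) give the upper bound, with one constant $L$ for all fields in which $m$ is invertible.

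{\it The lower bound.} Let $\cha\K$ divide $m$. The factors of $Y$ provide classes $\xi_1,\dots,\xi_{r-1}\in H^2(B;\K)$ with nonzero product. This product has degree $2(r-1)<n-1$. By the Mayer--Vietoris sequence of $S^n$, its restriction to $P$ is nonzero. Poincar\'e duality gives a class $\xi_r\in H^*(P;\K)$ of positive degree with
$$
\la\xi_1\cdots\xi_r,[P]\ra\neq0 .
$$
Put $P_j=P\times\{j\}$, and choose $*$ outside $B$ and its collar. Let $\tau_j$ generate $H^1(\R,\R\setminus\{j\};\K)$ and set
$$
u_j=\xi_j|_P\times\tau_j\in H^*(S^n,S^n\setminus P_j;\K).
$$
Since $\xi_j|_P$ has positive degree, it lifts to $H^*(P,P\setminus P_0;\K)$. So $u_j$ lifts to a letter with support $P_0\times\{j\}\subset B_j$. The word $w=u_1\cdots u_r$ has degree $n-1$. By Proposition~\ref{prop:word} and Lemma~\ref{lem:stretch}(i), it remains to show that $\la\kappa_w,x\ra\neq0$. For this computation we use the larger supports $P_j$.

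Let $D_j\supset B$ be the component of $S^n\setminus P_j$ that does not contain $*$. It retracts to $B$ and contains $P_{j+1}$. Write $e$ for the endpoint of a path. We claim that, for $j\le r-1$,
\begin{equation}\label{eq:stokes}
\kappa_{u_1\cdots u_j}=\pm\,e^*(\xi_1\cdots\xi_j)\quad\text{on the space of paths from $*$ to $D_j$.}
\end{equation}
Suppose that $1\le j\le r$ and, if $j>1$, that~\eqref{eq:stokes} holds for $j-1$. Integrate over $\Delta_j$ by first fixing $s=s_j$. The class $u_j$ is supported in $P_j$, which lies in $D_{j-1}$ if $j>1$. So the inner integral may be evaluated by~\eqref{eq:stokes} on the paths $\gamma|_{[0,s]}$. Thus $\kappa_{u_1\cdots u_j}$ is, up to sign, the integral over $s\in[0,1]$ of the pullback under $(\gamma,s)\mapsto\gamma(s)$ of the class
$$
\omega_j=(\xi_1\cdots\xi_j)|_P\times\tau_j\in H^*(S^n,S^n\setminus P_j;\K).
$$
For $j\le r-1$, the class $\omega_j$ is up to sign the coboundary of the class $\eta\in H^*(S^n\setminus P_j;\K)$ that equals $\xi_1\cdots\xi_j$ on $D_j$ and $0$ on the other component. By naturality of the coboundary map, the integral is $\pm$ the difference of the pullbacks of $\eta$ at $s=1$ and $s=0$. This proves~\eqref{eq:stokes} by induction.

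For $j=r$, the image of $\omega_r$ in $H^n(S^n;\K)$ is $\pm\la\xi_1\cdots\xi_r,[P]\ra$ times the generator. Since $x$ is adjoint to a map of degree $\pm1$, we obtain
$$
\la\kappa_w,x\ra=\pm\la\xi_1\cdots\xi_r,[P]\ra\neq0.\qedhere
$$
\end{proof}

Taking $r=\lfloor n/6\rfloor+1$ gives Theorem A(a). For integral classes we define critical levels as before.

\begin{corollary}\label{cor:Z}
For each metric $g_\eps$ in Theorem~\ref{thm:cup} there are classes $X_k\in H_{k(n-1)}(\Lambda;\Z)$ of infinite order, $k$ odd, and constants $C$ and $N\ge1$, such that
$$
\Cr(X_k)\ge rk-C,\qquad\Cr(N^kX_k)\le(1+\eps L)k .
$$
\end{corollary}

\begin{proof}
Take $X_k=i_*x^k$. It is nonzero over every field, by the proof of Lemma~\ref{lem:based}. Reduction modulo a prime dividing $m$ does not raise the critical level, so Theorems~\ref{thm:res} and~\ref{thm:cup} give the first inequality. The second follows by concatenating $k$ copies of the cycle from Lemma~\ref{lem:acyclic}.
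\end{proof}

{\bf Linking numbers. }
The opposite inequality between the frequencies comes from a link whose linking number is $m$.

\begin{theorem}\label{thm:link}
Let $n\ge5$ and $m\ge2$. There are a constant $L$ and Riemannian metrics $g_\eps$ on $S^n$, $\eps>0$, such that
\begin{align*}
(n-1)\lambda_\K(g_\eps)&\le1+\eps L &&\text{if $\cha\K$ divides $m$,}\\
(n-1)\lambda_\K(g_\eps)&\ge2 &&\text{otherwise.}
\end{align*}
\end{theorem}

\begin{proof}
{\it The construction.} Put $a=2$ and $b=n-3\ge2$. Choose embedded spheres $S,S'\subset\R^{n-1}$, of dimensions $a$ and $b$, that meet in $m$ positive and $m$ negative points and are orthogonal affine subspaces near these points. For instance, $S'$ can be a connected sum of $m$ small spheres, each meeting $S$ twice. Let $\varphi:\R^{n-1}\to\R$ be smooth with compact support, equal to $1$ near the positive points and to $-1$ near the negative ones. Set
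$$
Z=S\times\{0\},\qquad Z'=\{(\theta,\varphi(\theta))\mid\theta\in S'\}.
$$
These are disjoint spheres in $\R^n$. For small $\delta>0$, choose a smooth nonincreasing function $\chi$ with $\chi(0)=\frac12$ that vanishes near $[\delta^2,\infty)$. Define
\begin{align*}
h_1(\theta,s)&=\chi\bigl(\dist(\theta,S)^2+s^2\bigr),\\
h_2(\theta,s)&=\chi\bigl(\dist(\theta,S')^2+(s-\varphi(\theta))^2\bigr).
\end{align*}
Let $W\subset S^n$ be the set where both arguments of $\chi$ are at least $\delta^2$, including the point $*$. It is simply connected because $Z$ and $Z'$ have codimension at least $3$.

{\it The lower bound.} The Thom classes $u,u'$ of $Z,Z'$ are letters of degrees $b$ and $a$. The number $\la\kappa_{uu'},x\ra$ is the signed count of vertical lines that meet first $Z$ and then $Z'$. These are the lines over the positive points, so $\la\kappa_{uu'},x\ra=\pm m$. If $m\ne0$ in $\K$, we conclude by Proposition~\ref{prop:word} and Lemma~\ref{lem:stretch}(i).

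{\it The upper bound.} Let $\Omega_c=\{v\le c\}\subset\Omega$. We show that the image of $x$ in $H_{n-1}(\Omega,\Omega_1;\Z)$ is divisible by $m$. Then, for each of the finitely many primes dividing $m$, the class $x$ is represented by a cycle in $\Omega_1$ modulo that prime, and Lemma~\ref{lem:stretch}(ii) applies.

A {\em crossing disc} for $Z$ is a map $(D^b,\p D^b)\to(\Omega_1,\Omega_0)$ of the following kind. Identify $D^b$ with the normal $\delta$-disc of $S$ at some point, respecting the coorientation. The loop associated to $\theta\in D^b$ runs inside $W$ from $*$ to $(\theta,-\delta)$, goes up vertically to $(\theta,\delta)$, and returns to $*$ inside $W$. The two paths in $W$ depend continuously on $\theta$. Since $S$ is connected and $W$ is simply connected, any two crossing discs for $Z$ are homotopic as maps of pairs. The same holds for crossing discs for $Z'$, which are parametrized by $D^a$ and use the segments $\{\theta\}\times[\varphi(\theta)-\delta,\varphi(\theta)+\delta]$. Concatenating a disc for $Z$ and a disc for $Z'$, in the two possible orders, thus gives well-defined classes
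$$
A,\ A'\in H_{n-1}(\Omega,\Omega_1;\Z).
$$

Along a vertical line each $h_j$ has variation at most $1$. Both are nonzero only if $\theta$ lies in one of the $2m$ boxes $D^b\times D^a$ around the points of $S\cap S'$, whose factors are the normal $\delta$-discs of $S$ and $S'$. So the image of $x$ is the sum of the relative classes of these boxes.

Consider the box around a positive point. The line over $(\zeta,\zeta')$ consists of a vertical segment near $Z$, then one near $Z'$, and three paths in $W$. Slide the first segment horizontally to $(\zeta,0)$ and the second to $(0,\zeta')$, and drag the three paths along inside $W$. Since the box is contractible and $W$ is simply connected, we can further deform these paths to obtain the concatenation of two crossing discs. Over the boundary of the box one of the two segments lies in $W$ throughout, so this is a homotopy of pairs. The box therefore contributes $\pm A$, with a sign determined by the sign of the intersection point. In the same way, all negative points contribute the same class $\pm A'$. The image of $x$ is $m(\pm A\pm A')$.
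\end{proof}

\section{Action windows away from resonance}\label{sec:windows}

We fix a starshaped domain $V\subset T^*S^n$ and a field $\K$, and write $\lambda=\lambda_\K$. Endpoints of action windows are always taken to be nonzero, with absolute value outside the action spectrum. The spectrum is closed and has measure zero. Each argument below involves countably many endpoints, obtained from a few free parameters by adding constants, so it suffices to choose these parameters generically.

{\bf Filtered Rabinowitz loop homology. }
We use the following known facts about the Rabinowitz Floer homology $\wh H_*$ of $\p V$.

\begin{enumerate}
\item[(R1)] For real $a<b$ there are finite dimensional groups $\wh H_*^{(a,b)}$, with natural maps that raise the endpoints and with exact sequences of triples. For $0<a<b$ we have $\wh H_*^{(a,b)}=SH_*^{(a,b)}$. One defines $\wh H_*^{<b}=\varprojlim_a\wh H_*^{(a,b)}$ and $\wh H_*=\varinjlim_b\wh H_*^{<b}$. See~\cite{CO} and~\cite[\S2]{CHO}.

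\item[(R2)] There are associative products of degree $-n$,
$$
\wh H^{<c}\otimes\wh H^{<c'}\to\wh H^{<c+c'},\qquad\wh H^{<c}\otimes\wh H^{(a,b)}\to\wh H^{(a+c,b+c)},
$$
compatible with the natural maps. For $c>0$ the unit $1\in\wh H_n^{<c}$ acts as the natural map. See~\cite[\S10]{CO} and~\cite[\S2]{CHO}.

\item[(R3)] The ring $\wh H_*$ does not depend on $V$. It contains an invertible element $y$, the Uebele class, and multiplication by $y$ raises degrees by $\nu=2n-2$. See~\cite{Uebele} and~\cite[\S3]{COS}.

\item[(R4)] For large $j$ we have $\wh H_j\cong H_j\Lambda$ and $\wh H_{-j}\cong H^{1+j}\Lambda$. A class $X$ in the first group comes from $\wh H^{<c}$ whenever $c>\Cr(X)$. A class $\xi$ in the second comes from $\wh H^{<c}$ whenever $c>-\ccr(\xi)$. See~\cite[\S2]{CHO}.

\item[(R5)] If $SH_j^{(a,b)}\ne0$ with $0<a<b$, then there is a closed Reeb orbit $\gamma$ with $\ell(\gamma)\in[a,b]$ and $|\hat i(\gamma)-j|\le n$. This is the usual bound on the degrees of local homology, see~\cite[Chapter~10]{Long} and~\cite[\S7]{COS}.
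\end{enumerate}

The average indices of the orbits of bounded action are bounded. So (R5) shows that $SH_j^{<c}$ and $SH_j^{(a,c)}$, $0<a<c$, vanish when $|j|$ exceeds a constant depending only on $c$.

The next proof controls a filtration by multiplying with two mutually inverse classes. This device is familiar from the study of spectral norms and boundary depth, see for instance~\cite{KiS}.

\begin{lemma}\label{lem:window}
There are constants $C_0,C_2>0$ with the following property. If $a>0$ and $|a-\lambda j|\ge C_2$, then the natural map
$$
SH_j^{(a,\,a+C_0+1)}\longrightarrow SH_j^{(a+C_0,\,a+2C_0+1)}
$$
is zero.
\end{lemma}

\begin{proof}
Put $\mu=\lambda\nu$. By (R3), (R4) and both parts of Theorem~\ref{thm:res}, there is $C_1>0$ such that for every $k\in\Z$ the class $y^k$ comes from an element
$$
y_k\in\wh H^{<k\mu+C_1}.
$$
The elements $y_ky_{-k}-1$ lie in the kernel of $\wh H_n^{<2C_1}\to\wh H_n$. By (R1) this kernel is a quotient of $SH_{n+1}^{>2C_1}$. The latter group is finite dimensional, as it lies between $H_{n+1}\Lambda$ and $SH_n^{<2C_1}$ in an exact sequence. So the whole kernel dies at some finite level $C_0>2C_1$, and
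$$
y_ky_{-k}=1\quad\text{in }\wh H_n^{<C_0}\quad\text{for all }k\in\Z .
$$
By (R2), for every $k$ the map in the statement now factors through multiplication by $y_{-k}$, and hence through the group
$$
\wh H_{j-k\nu}^{(a',\,a'+C_0+1)},\qquad a'=a-k\mu+C_1 .
$$
Choose $k$ with $a'\in[1,1+\mu)$. The window then lies in a fixed compact subset of $(0,\infty)$. By (R5) the group vanishes when $|j-k\nu|>N_0$, for a constant $N_0$. Finally
$$
\lambda\,|j-k\nu|=|\lambda j-k\mu|\ge|\lambda j-a|-(1+\mu+C_1),
$$
so any $C_2>\lambda N_0+1+\mu+C_1$ will do.
\end{proof}

\begin{proposition}\label{prop:off}
For all sufficiently large $j$ and all $t>0$ the following hold.

(i) If $t\le\lambda j-C_2$, then the map $SH_j^{<t}\to SH_j^{<t+C_0}$ is zero.

(ii) If $t\ge\lambda j+C_2$, then the map $SH_j^{>t}\to SH_j^{>t+C_0}$ is zero.
\end{proposition}

\begin{proof}
Write $R=C_0+1$.

(i) Let $R<s\le t$. The map $SH_j^{<s}\to SH_j^{(s-1,s+C_0)}$ factors through $SH_j^{(s-R,s)}$, so it is zero by Lemma~\ref{lem:window}. By exactness, $SH_j^{<s}$ and $SH_j^{<s-1}$ have the same image in $SH_j^{<s+C_0}$, and hence in $SH_j^{<t+C_0}$. Starting from $s=t$ and repeating this step, we reach some $s\le R$. There $SH_j^{<s}=0$ if $j$ is large.

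(ii) Let $b\ge t+R+1$. The map $SH_j^{(t,b)}\to SH_j^{(b-1,b+C_0)}$ factors through $SH_j^{(b-R,b)}$, so it is zero by Lemma~\ref{lem:window}. Thus $SH_j^{(t,b)}$ and $SH_j^{(t,b-1)}$ have the same image in $SH_j^{>t}$. It follows that every class in $SH_j^{>t}$ comes from $SH_j^{(t,t+R)}$. One more application of Lemma~\ref{lem:window} shows that it vanishes in $SH_j^{>t+C_0}$.
\end{proof}

\section{Twist and density}\label{sec:twist}

Suppose that no closed orbit has action near $t$ and average index near $j$. Proposition~\ref{prop:off} then gives a vanishing statement over each field. Between two resonance lines, the statements for the two fields are incompatible over $\Z$.

\begin{theorem}[Twist theorem]\label{thm:twist}
Let $V\subset T^*S^n$, $n\ge3$, be a fiberwise starshaped domain, and suppose that $\alpha_{\K'}<\alpha_\K$ for two fields. There is $C>0$ such that for all real $t,q$ with $\alpha_{\K'}t\le q\le\alpha_\K t$ there is a closed Reeb orbit $\gamma$ on $\p V$ with
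$$
|\ell(\gamma)-t|\le C,\qquad|\hat i(\gamma)-q|\le C .
$$
\end{theorem}

\begin{proof}
We have $\lambda_\K<\lambda_{\K'}$. The conclusions of Proposition~\ref{prop:off} remain true when $C_0$ and $C_2$ are increased, so we may use the same constants for both fields. Let $j$ be a large odd multiple of $n-1$. Then $H_j(\Lambda;\Q)\neq0$, since it contains $i_*x^{j/(n-1)}$. Let $t$ be generic with
\begin{equation}\label{eq:between}
\lambda_\K j+C_2\le t\le\lambda_{\K'}j-C_2 .
\end{equation}
Every point of the sector in the statement is at bounded distance from such a pair $(t,j)$. So it suffices to find a closed orbit with $\ell(\gamma)\in[t,t+C_0]$ and $|\hat i(\gamma)-j|\le n+1$.

Suppose that there is none. By (R5), the groups $SH_j^{(t,t+C_0)}$ and $SH_{j+1}^{(t,t+C_0)}$ vanish over every field. Therefore the maps
$$
SH_j^{<t}\to SH_j^{<t+C_0},\qquad SH_j^{>t}\to SH_j^{>t+C_0}
$$
are injective over every field. By~\eqref{eq:between} and Proposition~\ref{prop:off}, the first map is zero over $\K'$ and the second is zero over $\K$. Hence
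$$
SH_j^{<t}(V;\K')=0,\qquad SH_j^{>t}(V;\K)=0 .
$$
Now consider the exact sequence with integer coefficients
$$
SH_j^{<t}(V;\Z)\to H_j(\Lambda;\Z)\to SH_j^{>t}(V;\Z)\to SH_{j-1}^{<t}(V;\Z).
$$
The first, second and fourth groups are finitely generated, and hence so is the third. By the universal coefficient theorem, the first and third groups have rank zero. This contradicts $H_j(\Lambda;\Q)\ne0$.
\end{proof}

\begin{theorem}[Density theorem]\label{thm:density}
In the setting of Theorem~\ref{thm:twist} there is $c>0$ such that, for every interval $I\subset[\alpha_{\K'},\alpha_\K]$ of positive length and all sufficiently large $T$,
$$
\sum_{\gamma\in\cS(I,T)}\frac1{\hat i(\gamma)}\ge c\,|I|\,T .
$$
In particular, the mean frequencies of the closed orbits are dense in $[\alpha_{\K'},\alpha_\K]$, and $\limsup_{T\to\infty}\#\cS(I,T)/T^2>0$.
\end{theorem}

\begin{proof}
The triangle $\{(t,q)\mid0<t\le T,\ q/t\in I\}$ has area $|I|T^2/2$. For large $T$ it contains at least $c_1|I|T^2$ disjoint closed squares of side $2C$ parallel to the axes, where $c_1>0$ depends only on $C$. By Theorem~\ref{thm:twist}, each square contains the point $(\ell,\hat i)$ of a closed orbit.

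These orbits are distinct. Iteration preserves the mean frequency, so each of them is an iterate of an element of $\cS(I,T)$. A simple orbit $\gamma$ has at most $T/\ell(\gamma)$ iterates of action at most $T$. Hence
\begin{equation}\label{eq:sum}
\sum_{\gamma\in\cS(I,T)}\frac1{\ell(\gamma)}\ge c_1|I|\,T .
\end{equation}
Since $0<\hat i(\gamma)\le\alpha_\K\ell(\gamma)$ for $\gamma\in\cS(I,T)$, the first assertion holds with $c=c_1/\alpha_\K$. If we had $\#\cS(I,T)=o(T^2)$, then summation by parts would show that the left-hand side of~\eqref{eq:sum} is $o(T)$, which is impossible.
\end{proof}

\begin{corollary}\label{cor:indep}
Let $V\subset T^*S^n$, $n\ge3$, be fiberwise starshaped. Suppose that the number of simple closed Reeb orbits of action at most $T$ is $o(T^2)$, or that their mean frequencies form a nowhere dense set. Then the global mean frequency is the same for all fields. \qed
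\end{corollary}

\begin{corollary}[Stability]\label{cor:stable}
Let $n\ge5$ and $1\le R<\max\{2,\lfloor n/6\rfloor+1\}$. There is a Riemannian metric $g$ on $S^n$ such that Theorems~\ref{thm:twist} and~\ref{thm:density} apply to every fiberwise starshaped domain $V$ with
$$
D^*_gS^n\subset V\subset R\,D^*_gS^n .
$$
In particular, they apply to every Finsler metric $F$ with $|\cdot|_g\le F\le R\,|\cdot|_g$.
\end{corollary}

\begin{proof}
Use Theorem~\ref{thm:cup} if $n\ge6$, and Theorem~\ref{thm:link} if $n=5$. For small $\eps$ we obtain a metric $g=g_\eps$ and two fields with $\lambda_{\K'}(g)>R\,\lambda_\K(g)$. By~\eqref{eq:mono},
$$
\lambda_\K(V)\le R\,\lambda_\K(g)<\lambda_{\K'}(g)\le\lambda_{\K'}(V).\qedhere
$$
\end{proof}

\begin{remark}
No neighbourhood of the round metric has this property, since Katok metrics with finitely many closed geodesics come arbitrarily close to it~\cite{Ziller}. By contrast, the metric $g$ in Corollary~\ref{cor:stable} is not within a factor $R$ of any Zoll metric, nor of any Finsler metric with finitely many closed geodesics.
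\end{remark}

\begin{thebibliography}{99}

\bibitem{Abouzaid} M.~Abouzaid. Symplectic cohomology and Viterbo's theorem. In {\em Free loop spaces in geometry and topology}, IRMA Lect. Math. Theor. Phys. 24, Eur. Math. Soc., 2015.

\bibitem{Albach} B.~Albach. Quadratic growth of geodesics on the two-sphere. arXiv:2508.00147.

\bibitem{CL} G.~R. Chambers and Y.~Liokumovich. Optimal sweepouts of a Riemannian 2-sphere. {\em J. Eur. Math. Soc.} 21, 2019.

\bibitem{Chen} K.-T. Chen. Iterated path integrals. {\em Bull. Amer. Math. Soc.} 83, 1977.

\bibitem{CDZ} Z.~Chen, S.~Deng and H.~Zhang. Infinitely many closed geodesic images on simply connected compact rank-one symmetric spaces. arXiv:2610.21054.

\bibitem{CHO} K.~Cieliebak, N.~Hingston and A.~Oancea. Poincar\'e duality for loop spaces. arXiv:2008.13161.

\bibitem{CO} K.~Cieliebak and A.~Oancea. Symplectic homology and the Eilenberg--Steenrod axioms. {\em Algebr. Geom. Topol.} 18, 2018.

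\bibitem{COS} K.~Cieliebak, A.~Oancea and E.~Shelukhin. Resonances and string point invertibility for compact rank one symmetric spaces. arXiv:2608.04691.

\bibitem{CJY} R.~L. Cohen, J.~D.~S. Jones and J.~Yan. The loop homology algebra of spheres and projective spaces. In {\em Categorical decomposition techniques in algebraic topology}, Progr. Math. 215, Birkh\"auser, 2004.

\bibitem{EH} I.~Ekeland and H.~Hofer. Convex Hamiltonian energy surfaces and their periodic trajectories. {\em Comm. Math. Phys.} 113, 1987.

\bibitem{HR} N.~Hingston and H.-B. Rademacher. Resonance for loop homology of spheres. {\em J. Differential Geom.} 93, 2013. arXiv:1105.0783.

\bibitem{KS} Y.~Kawamoto and E.~Shelukhin. Spectral invariants over the integers. {\em Adv. Math.} 458, 2024.

\bibitem{KiS} A.~Kislev and E.~Shelukhin. Bounds on spectral norms and barcodes. {\em Geom. Topol.} 25, 2021.

\bibitem{Long} Y.~Long. {\em Index theory for symplectic paths with applications}. Progr. Math. 207, Birkh\"auser, 2002.

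\bibitem{OAI} OpenAI. Infinitely many closed geodesic images on every Riemannian sphere. Preprint, github.com/openai/math, September 2026.

\bibitem{Rad} H.-B. Rademacher. The Fadell--Rabinowitz index and closed geodesics. {\em J. London Math. Soc.} (2) 50, 1994.

\bibitem{Serre} J.-P. Serre. Groupes d'homotopie et classes de groupes ab\'eliens. {\em Ann. of Math.} (2) 58, 1953.

\bibitem{Uebele} P.~Uebele. Periodic Reeb flows and products in symplectic homology. {\em J. Symplectic Geom.} 17, 2019.

\bibitem{Ziller} W.~Ziller. Geometry of the Katok examples. {\em Ergodic Theory Dynam. Systems} 3, 1983.

\end{thebibliography}

\end{document}
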